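\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Len}{\mathrm{Len}}
\newcommand{\der}{\Rightarrow^{*}}
\newcommand{\cuts}{\mathcal{C}}

\title{Context-Free Languages:\\ Testing with a Sublinear Number of Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alon, Krivelevich, Newman and Szegedy proved that membership in a regular language can be tested by reading a constant number of letters, and that some context-free languages require $\Omega(\sqrt n)$ queries on words of length $n$. For general context-free languages, no tester with $o(n)$ queries was known.

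We give such a tester. For every context-free language $L$ and every $\eps>0$, it makes $O(n/2^{(\log n)^c})$ nonadaptive queries, where $c>0$ depends on $L$ and $\eps$. The proof is an approximate depth reduction over the $(\min,+)$ semiring, modelled on Koiran's reduction of arithmetic circuits to depth four through branching programs. With the same number of queries we estimate, up to an additive error $\eps n$:
\begin{itemize}
\item[-] The Hamming distance from a word to any fixed context-free language.
\item[-] The optimal score in the RNA folding problem.
\end{itemize}
\end{abstract}

\section{Introduction}

Alon, Krivelevich, Newman and Szegedy showed that every regular language can be tested with a number of queries that does not depend on the length of the input~\cite{AKNS}. Here an $\eps$-tester for a language $L$ is a randomized algorithm with query access to a word $w$ of known length $n$. It must accept with probability at least $2/3$ if $w\in L$. It must reject with probability at least $2/3$ if $w$ differs in more than $\eps n$ positions from every word of $L$ of length $n$. The same authors showed that their theorem fails at the next level of the Chomsky hierarchy: testing whether $w$ is a concatenation of two palindromes of even length requires $\Omega(\sqrt n)$ queries.

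Is there a context-free language whose testers must read a constant fraction of the input? Sublinear testers are known for particular languages, such as the Dyck languages~\cite{PRR,FMS}. For the class as a whole, Goldreich, Gur and Rothblum~\cite{GGR} point out that no nontrivial tester is known, and we are not aware of one found since.

We show that there is no such language. By Theorem~\ref{main}, the distance from $w$ to a fixed context-free language can be estimated within $\eps n$ from
\[
O\bigl(n/2^{(\log n)^c}\bigr)
\]
nonadaptive queries, where $c>0$ depends on the language and on $\eps$. In particular every context-free language has a sublinear tester, even a tolerant one. We make no assumption of determinism or unambiguity. Our bound is still far from the $\Omega(\sqrt n)$ lower bound, and we do not know whether $n^{1-\Omega(1)}$ queries always suffice. We count only queries and do not analyse running time.

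\subsection{Main Ideas and Comparison with Previous Work}

The closest general result assumes that the tester is helped by an untrusted proof.

\begin{theorem}[\cite{GGR}]\label{ggr}
For every context-free language and every $t\le n$, there is a tester which uses a proof of $O(t\log n)$ bits and makes $O(n/(\eps t))$ queries.
\end{theorem}

The proof cuts a derivation tree into about $t$ parts, and the tester checks a few of them at random. To remove the proof by a union bound, one has to check about as many parts as the proof has bits. This means reading the whole word. Even a constant number of bits per part would be too many: we need $o(1)$ bits per part.

We treat this as a problem of depth reduction. The distance to a context-free language is computed by the usual parsing circuit over the $(\min,+)$ semiring. Koiran~\cite{Koiran} reduces the depth of a circuit in two steps. He first converts it into a branching program. He then cuts the program into blocks and sums over all sequences of vertices at the cuts, as Agrawal and Vinay~\cite{AV} do for matrix powering. He observes that the second step can be iterated, and that the construction is valid over semirings. Over $(\min,+)$, each iteration produces a minimum of sums of $t$ block values. If the minimum had only $2^{o(t)}$ arguments, we could estimate all these sums at once from a random fraction of the input.

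The exact construction gives $n^{\Theta(t)}$ arguments, so we replace both steps by approximate versions.
\begin{itemize}
\item[(i)] After changing $O(\eps n)$ letters, any derivation tree consists essentially of a few long paths with small subtrees attached. Each path is a run of a branching program with two reading heads.
\item[(ii)] At a suitable scale, a typical stretch of such a run uses each transition either never or at an almost constant rate. It can then be rerouted, with few changes, through one of $2^{o(t)}$ sequences of cut points fixed in advance.
\end{itemize}
Hamming distance makes both steps delicate. The letters that we keep must stay at exactly the same positions, since a shift by one position can destroy a palindrome.

Several ingredients come from elsewhere. Sampling a hierarchy of intervals was used for edit distance by Andoni, Krauthgamer and Onak~\cite{AKO}. The idea of sampling an alignment at scales where it is almost straight is taken from the approximation schemes of Mao and Rubinstein~\cite{MR} for edit distance and longest common subsequence, whose saving over quadratic time has the same form as our saving. An almost linear time scheme for edit distance is given in~\cite{OAI}. These works concern the alignment of two strings, and we use none of their theorems. Our Lemma~\ref{regularity} is a version with relative error of the regularity lemma for words~\cite{APP}. Building walks from edge counts by Euler's theorem is a standard technique for Parikh images~\cite{SSMH}.

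\subsection{Organization of the paper}

Section~\ref{models} defines the branching program attached to a grammar. Step (i) is carried out in Section~\ref{tobp}. Step (ii) is carried out in Section~\ref{toformula}, which ends with our depth reduction theorem. In Section~\ref{tosample} we evaluate the resulting formulas from a sample and obtain the tester. Section~\ref{rna} gives the application to RNA folding.

\section{Grammars and Branching Programs}\label{models}

We work with a slight generalization of Hamming distance. Fix finite alphabets $\Sigma$ and $\Gamma$, a cost function $\kappa:\Sigma\times\Gamma\to[0,1]$ and a context-free language $L\subseteq\Gamma^*$. Given an input $w\in\Sigma^n$, the \emph{cost} of $v\in\Gamma^n$ is $\sum_i\kappa(w_i,v_i)$. The least cost of a word of $L\cap\Gamma^n$ is denoted $\dist(w,L)$. We assume that $L\cap\Gamma^n$ is nonempty, which can be checked without queries.

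Fix a grammar in Chomsky normal form for the nonempty words of $L$, in which every nonterminal derives some terminal word. Let $0<\eps\le 1/2$ and $q=\lceil 1/\eps\rceil$. Unless stated otherwise, implied constants depend only on the grammar, and $n$ is sufficiently large in terms of the grammar and $\eps$. We write $\log$ for the logarithm to base 2.

The nodes of a derivation tree are labelled by nonterminals, and its leaves correspond to rules $A\to a$. The \emph{size} of a node, or of its subtree, is the number of leaves in that subtree. A tree of size $n$ has $2n-1$ nodes.

\begin{definition}
A \emph{trunk} with $r$ leaves is a union of $r$ paths from the root to distinct leaves. The maximal subtrees disjoint from the trunk are its \emph{hanging subtrees}. Cutting the trunk below each node which has two children in it, we obtain $2r-1$ vertical paths called \emph{segments}.
\end{definition}

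Let $\Len(A)$ be the set of lengths of the terminal words derived from $A$. By Parikh's theorem~\cite{Parikh} this set is ultimately periodic, so it is recognized by a unary finite automaton. We can therefore build a finite directed multigraph as follows. Its vertices include the nonterminals. For each rule $A\to BC$ it contains two gadgets, each with its own edges and inner vertices:
\begin{itemize}
\item[-] a \emph{left} gadget from $A$ to $C$, whose traversals have exactly the lengths in $\Len(B)$;
\item[-] a \emph{right} gadget from $A$ to $B$, whose traversals have exactly the lengths in $\Len(C)$.
\end{itemize}
A traversal visits nonterminal vertices only at its two ends, and is called an \emph{excursion}. We denote by $E$ the edge set of this graph. It depends only on the grammar.

A \emph{configuration} is a triple $(v,i,j)$, where $v$ is a vertex and $0\le i\le j\le n$. It indicates that positions $i+1,\ldots,j$ remain to be generated. An edge of a left gadget covers position $i+1$ and increments $i$. An edge of a right gadget covers position $j$ and decrements $j$. The configurations are the vertices of our branching program, and a path in it is called a \emph{run}.

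An excursion in the left gadget of $A\to BC$ covers an interval of positions. Its cost is the least cost, on this interval, of a word derived from $B$. For the right gadget we use $C$ instead. The cost of a run is the total cost of its complete excursions, plus 1 for each step that is not in a complete excursion. Cost is at most length, and it is subadditive under concatenation.

A \emph{piece} is a pair $(P,Q)$ of configurations joined by some run. All these runs have the same length and cover the same two intervals, the left and right \emph{sides} of the piece. We denote their least cost by $\opt(P,Q)$. It depends only on the letters of $w$ in the two sides.

Each segment of a trunk gives a run, with one excursion for each subtree hanging from it. Conversely, any run with the same two ends gives a derivation that can replace the segment and its hanging subtrees, and whose letters have the same total cost as the run.

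\begin{definition}
Take a derivation tree of size $n$ from the start symbol, a trunk, and some subruns of length $W$ of the runs of its segments, no two of which share a step. The set $\Pi$ of the corresponding pieces is a \emph{plan} of scale $W$. For a function $f$ on pieces, we put
\[
f[\Pi]=n-W|\Pi|+\sum_{(P,Q)\in\Pi}f(P,Q).
\]
\end{definition}

Note that the set of plans does not depend on $w$.

\begin{lemma}\label{plans}
For every plan $\Pi$ we have $\dist(w,L)\le\opt[\Pi]$.
\end{lemma}
\begin{proof}
Replace each chosen subrun by a cheapest run with the same ends, and convert the runs back into a derivation tree. The other steps and the leaves of the trunk cover $n-W|\Pi|$ positions. By subadditivity each of them adds at most 1 to the cost.
\end{proof}

\section{From Derivation Trees to Branching Programs}\label{tobp}

We want a trunk with few leaves whose hanging subtrees are mostly small. A balanced binary tree has no such trunk, so we may have to rebuild the tree. Call a nonterminal $A$ \emph{branching} if $A\der xAyAz$ for some terminal words $x,y,z$. We refer to the two occurrences of $A$ on the right as \emph{holes}.

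\begin{lemma}\label{period}
Let $A$ be branching and let $u\in\Len(A)$. There is an integer $d\ge1$, depending only on $A$, such that:
\begin{itemize}
\item[(i)] All elements of $\Len(A)$ are congruent to $u$ modulo $d$, and all integers in this class above some constant belong to $\Len(A)$.
\item[(ii)] There is a derivation $A\der xAyAz$ of constant size with $|x|\equiv|z|\equiv0$ and $|y|\equiv-u \pmod d$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider the lengths $|\alpha\beta|$ for all derivations $A\der\alpha A\beta$ with $\alpha,\beta$ terminal, and let $d$ be their greatest common divisor. These lengths are closed under addition, so they include all large multiples of $d$. For any derivation $A\der xAyAz$ and any $\lambda\in\Len(A)$, filling one hole shows that
\begin{equation}\label{cong}
|xyz|+\lambda\equiv0\pmod d .
\end{equation}
This proves (i).

Fix one such derivation. Once the holes are filled, they are preceded by $|x|$ and $|x|+u+|y|$ letters modulo $d$. Substitute the derivation $d-1$ times into the first hole, each time keeping the first of the two new holes and filling the other with a fixed word. Do the same in the second hole, each time keeping the second new hole. Both offsets are multiplied by $d$. The new derivation therefore has $|x|\equiv0$ and $u+|y|\equiv0$, and then $|z|\equiv0$ by~(\ref{cong}).
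\end{proof}

\begin{lemma}\label{comb}
Let $m$ be sufficiently large in terms of the grammar and $\eps$, and let $b\ge m^2$. Let $U$ be a derivation tree of size $u\ge b^2$ whose root label $A$ is branching, and which has $N$ nodes of size greater than $m$.

There is a derivation tree $U'$ with the same size and root label, and a trunk of $U'$ with one leaf, with the following property. All but $O(\eps u+N)$ positions carry the same letter in $U$ and $U'$, and lie in hanging subtrees of size at most $b$.
\end{lemma}
\begin{proof}
Call the maximal subtrees of $U$ of size at most $m$ \emph{atoms}. There are $N+1$ of them, and they partition the positions. Take $\lfloor(1-\eps)u/b\rfloor$ consecutive intervals of length $b$, starting at the first position. For such an interval $I$, let $r_I$ be the number of atoms meeting it. Then $\sum_I r_I\le N+1+u/b$.

Let $K$ be a large constant. The \emph{core} of $I$ consists of the atoms that lie in $I$ at distance at least $Kr_I$ from both of its ends. At most $2(Kr_I+m)$ positions of $I$ are outside its core. Hence only $O(\eps u+N)$ positions of $U$ are outside all cores. It remains to place the cores in hanging subtrees of size at most $b$, without moving them.

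We first derive each nonempty core from $A$ with a short padding. The paths from the root of $U$ to the atoms of the core form a tree. Cut it below the nodes which have two children in it, obtaining fewer than $2r_I$ vertical paths. Each of these paths, with the subtrees attached to it outside the core, is a derivation $B\der\alpha B'\beta$. The letters of $\alpha$ lie to the left of the whole core, and those of $\beta$ to its right.

Let $d$ be as in Lemma~\ref{period}. Replace this derivation by a shortest derivation $B\der\alpha'B'\beta'$ such that $|\alpha'|\equiv|\alpha|\pmod d$, $\alpha'$ is empty if $\alpha$ is, and $\beta'$ is empty if $\beta$ is. There are finitely many cases, so $|\alpha'\beta'|=O(1)$. The emptiness conditions keep the core contiguous. We obtain a word derived from $A$ which consists of the core and at most $K_0r_I$ letters on each side, for a constant $K_0$ independent of $K$. Place it so that the core keeps its position. It then starts after a multiple of $d$ positions, and lies in $I$ at distance at least $K-K_0$ from both ends.

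Let $S_1,\ldots,S_p$ be the words placed in this way, from left to right. If $p=0$, take $U'=U$. Otherwise apply the derivation of Lemma~\ref{period}(ii) $2p$ times, always continuing in the second hole. We can derive in this way any word
\[
xF_1y\;xS_1y\;xF_2y\;xS_2y\cdots xF_py\;xS_py\;F_{p+1}\,z^{2p},
\]
where the fillers $F_i$ are derived from $A$. The positions of the $S_i$ and the total length $u$ prescribe the lengths of the fillers. Modulo $d$, each $S_i$ starts after $0$ positions and ends after $u$ positions. The prescribed lengths are therefore congruent to $u$:
\[
|F_1|\equiv-|y|,\qquad |F_i|\equiv-u-2|y|\quad(1<i\le p),\qquad |F_{p+1}|\equiv-|y| .
\]
The first $p$ of them are large if $K$ is large. The last one is large because at least $\eps u$ positions follow $S_p$, while $p\le u/b$. By Lemma~\ref{period}(i) the fillers exist.

The trunk follows the second holes and ends at any leaf of $F_{p+1}$. The hanging subtree containing $S_i$ has size at most $|S_i|+|xyz|\le b$.
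\end{proof}

We now treat arbitrary trees. Put $J=q(q+1)$.

\begin{proposition}\label{linear}
Let $a_0<a_1<\cdots<a_J<n$ be integers with $a_{i+1}\ge a_i^2$, where $a_0$ is sufficiently large in terms of the grammar and $\eps$. Let $T$ be a derivation tree of size $n$.

There are an index $i<J$, a derivation tree $T'$ with the same size and root label, and a trunk of $T'$ with $O(n/a_{i+1})$ leaves, with the following property. All but $O(\eps n)$ positions carry the same letter in $T$ and $T'$, and lie in hanging subtrees of size at most $a_i$.
\end{proposition}
\begin{proof}
Since $T$ has fewer than $2n$ nodes, there is $g<q$ such that at most $2\eps n$ nodes have their size in $(m,\Lambda]$, where $m=a_{g(q+1)}$ and $\Lambda=a_{(g+1)(q+1)}$.

Say that two nonterminals are in the same \emph{class} if each occurs in a derivation from the other. Consider a node whose label is not branching. The nodes of its subtree with labels in the same class form a vertical path starting at that node, since two incomparable ones would make the label branching. We call it the \emph{class path} of the node.

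Mark the maximal nodes of size at most $\Lambda$. Whenever a marked node has a label that is not branching, also mark the roots of the subtrees attached to its class path. Nothing is marked below a marked node with a branching label. The marked ancestors of a leaf have labels in distinct classes, so the sizes of all marked nodes add up to $O(n)$. There are $q$ indices $i$ with $g(q+1)<i<(g+1)(q+1)$. For one of them, the marked nodes with size in $(a_i,a_{i+1}]$ have total size $O(\eps n)$.

Call a marked node \emph{big} if its size exceeds $a_{i+1}$. There are $O(n/a_{i+1})$ big nodes. Those with a branching label have disjoint subtrees of size at most $\Lambda$, which contain at most $2\eps n$ nodes of size greater than $m$ in total. Apply Lemma~\ref{comb} to each of these subtrees with $b=a_i$, and let $T'$ be the resulting tree. The number of exceptional positions is $O(\eps n)$.

Let $R$ consist of the nodes of size greater than $\Lambda$, the class paths of the other big nodes, and the trunks given by Lemma~\ref{comb}. This set is closed under taking parents, because the marked ancestors of a big node are big. At most $n/\Lambda+O(n/a_{i+1})$ of its nodes have no child in $R$. A subtree attached to $R$ either is a hanging subtree from Lemma~\ref{comb}, or has a marked root of size at most $a_{i+1}$. Hence all but $O(\eps n)$ positions lie in attached subtrees of size at most $a_i$. Finally, extend each node with no child in $R$ by a path to a leaf. This only breaks attached subtrees into smaller ones and removes $O(n/a_{i+1})$ positions from them.
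\end{proof}

\section{From Branching Programs to Formulas}\label{toformula}

We begin by finding a scale at which runs are regular. For a word $\rho$ over $E$, let $n_e(\rho)$ be the number of occurrences of the edge $e$. Suppose that $\rho$ has length $W$ and is cut into cells of length $\gamma$, and put $\mu_e=n_e(\rho)/W$. We say that $\rho$ is \emph{$(\delta,\gamma)$-uniform} if
\[
\sum_{\text{cells }x}|n_e(x)-\mu_e\gamma|\le\delta\mu_eW\qquad\text{for every }e\in E.
\]
The error is relative to the frequency of $e$, however small it may be. This is necessary because even a single step can shift everything that follows.

\begin{lemma}\label{regularity}
Let $0<\delta<1$, and let $S$, $M$, $h_0$ be positive integers with $M\ge S/(\eps\delta^2)$. Put $h_i=M^ih_0$. Consider a word over $E$ whose length is a multiple of $2^{h_q}$. There is an integer $h$ with $h_0\le h\le h_q-S$ such that, when the word is cut into windows of length $2^{h+S}$, all but an $O(\eps)$ fraction of them are $(\delta,2^h)$-uniform.
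\end{lemma}
\begin{proof}
Choose a position uniformly at random. Let $X^e_j$ be the frequency of $e$ in the window containing this position when the word is cut into windows of length $2^j$. The events $X_j^e>0$ increase with $j$. Hence for some $a\in\{h_0,\ldots,h_{q-1}\}$,
\begin{equation}\label{transition}
\sum_{e}\Pr[X^e_a=0\text{ and }X^e_{Ma}>0]\le\eps|E| .
\end{equation}
Put $\sigma=2^{-a-1}$ and $\phi_j=\sum_e\mathbb{E}\ln(\sigma+X^e_j)$. By concavity $\phi_j$ is nondecreasing, and its total increase is at most $|E|\ln(1+1/\sigma)=O(a)$. The interval $[a,Ma]$ contains $\Omega(Ma/S)$ consecutive subintervals of length $S$. For one of them, say $[h,h+S]$, we have $\phi_{h+S}-\phi_h=O(S/M)=O(\eps\delta^2)$.

Consider a window of length $2^{h+S}$, with frequencies $\mu_e$. Let $\mathbb{E}'$ denote the average over its positions. Pinsker's inequality, applied to the uniform distribution and the distribution proportional to $\sigma+X_h^e$, gives
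\[
G_e:=\mathbb{E}'\ln\frac{\sigma+\mu_e}{\sigma+X^e_h}\ \ge\ \frac12\left(\frac{\mathbb{E}'|X^e_h-\mu_e|}{\sigma+\mu_e}\right)^2 .
\]
The average of $\sum_eG_e$ over the windows is $\phi_{h+S}-\phi_h$. By Markov's inequality, all but an $O(\eps)$ fraction of the windows satisfy $\mathbb{E}'|X^e_h-\mu_e|\le\delta(\sigma+\mu_e)/2$ for every $e$. Such a window is $(\delta,2^h)$-uniform unless $0<\mu_e<\sigma$ for some $e$. In that case at least half of its subwindows of length $2^a$ contain no $e$, and their positions satisfy $X_a^e=0$ and $X^e_{Ma}>0$. By~(\ref{transition}) this concerns at most a $2\eps|E|$ fraction of the windows.
\end{proof}

We now fix the parameters. Let
\[
c_0=\frac1{17(1+J(q+2))},\qquad k=\lfloor(\log n)^{c_0}\rfloor .
\]
Let $\eta$ be the largest power of $1/2$ with $\eta\le\eps/k$, and let $t$ be the least power of 2 with $t\ge\eta^{-5}\log n$. Define $s$ by $2^s=t/\eta$, and put $S=ks$. Note that $\eta$ tends to $0$ as $n$ grows, and that $s=O(\log\log n)$.

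Let $h\ge1$ be an integer with $2^{h+S}\le n$. It determines the lengths
\[
W_j=2^{h+js}\quad(0\le j\le k),\qquad \beta_j=W_j/t=W_{j-1}/\eta\quad(1\le j\le k).
\]
A run of length $W_k$ is divided into \emph{windows of level $j$}, of length $W_j$. For $j\ge1$, such a window consists of $t$ \emph{blocks} of length $\beta_j$. Each block consists of $1/\eta$ windows of level $j-1$, which we call \emph{cells}. Let $\mu_e$ be the frequency of $e$ in the whole run. A window of level $j$ is \emph{regular} if
\begin{equation}\label{regular}
\sum_{\text{cells }x}|n_e(x)-\mu_eW_{j-1}|\le\eta^6\mu_eW_j\qquad\text{for every }e\in E.
\end{equation}

A \emph{cut} of a piece $(P,Q)$ of length $W_j$ is a sequence $P=P_0,P_1,\ldots,P_t=Q$ in which each $(P_{i-1},P_i)$ is a piece of length $\beta_j$. These pieces are the blocks of the cut. The exact block expansion of a branching program ranges over all cuts. The next lemma shows that for regular windows very few cuts are needed.

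\begin{lemma}\label{fewcuts}
For each piece $(P,Q)$ of length $W_j$, where $1\le j\le k$, there is a nonempty set $\cuts(P,Q)$ of at most $\exp(O(\eta^5t\log(1/\eta)))$ cuts, independent of $w$, with the following property.

Let $\rho$ be a regular window from $P$ to $Q$ in some run of length $W_k$. Then some run from $P$ to $Q$ passes through a cut of $\cuts(P,Q)$ and coincides with $\rho$ on all but an $O(\eta)$ fraction of the cells.
\end{lemma}
\begin{proof}
Write $\gamma=W_{j-1}$ and $\beta=\beta_j$. A \emph{guide} specifies, for each $e\in E$, a number $\mu_e\in\{0,1/W_k,2/W_k,\ldots,1\}$ and integers $y_{e,0}=0,y_{e,1},\ldots,y_{e,t}$ such that
\[
\sum_{i=1}^t|y_{e,i}-y_{e,i-1}|\le5\eta^5t .
\]
With $p=\lfloor5\eta^5t\rfloor$, the number of guides is at most $\bigl((n+1)\binom{2t+p}{p}\bigr)^{|E|}$. Since $\log n\le\eta^5t$, this is $\exp(O(\eta^5t\log(1/\eta)))$.

Put $g_e=\mu_e\gamma/5$, and let $\rho[\tau]$ denote the first $\tau$ steps of a run $\rho$. We say that $\rho$ \emph{follows} the guide if
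\[
\bigl|n_e(\rho[i\beta])-\mu_ei\beta-y_{e,i}\,g_e\bigr|\le g_e\qquad\text{for all }e\in E\text{ and }0\le i\le t.
\]
In particular, such a run avoids the edges with $\mu_e=0$. For each guide that is followed by some run from $P$ to $Q$, choose one such run, its \emph{representative}. Put the cut through which it passes in $\cuts(P,Q)$. Add one arbitrary cut to make the set nonempty.

Now let $\rho$ be as in the statement, and let the $\mu_e$ be the frequencies in the surrounding run of length $W_k$. We claim that $\rho$ follows a guide with these frequencies. If $\mu_e=0$, take all $y_{e,i}=0$. Otherwise put $D_i=(n_e(\rho[i\beta])-\mu_ei\beta)/g_e$. By~(\ref{regular}) we have $\sum_i|D_i-D_{i-1}|\le5\eta^5t$. Obtain $y_{e,i}$ by adding to $y_{e,i-1}$ the number $D_i-y_{e,i-1}$ rounded towards zero. The remainders $r_i=D_i-y_{e,i}$ satisfy $r_0=0$, $|r_i|<1$ and
\[
|y_{e,i}-y_{e,i-1}|+|r_i|=|D_i-y_{e,i-1}|\le|r_{i-1}|+|D_i-D_{i-1}| .
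\]
Summing over $i$ proves the claim. Let $\tilde\rho$ be the representative of this guide and let $P_0,\ldots,P_t$ be its cut. At each block boundary, the counts of $e$ in $\rho$ and $\tilde\rho$ differ by at most $2g_e$.

Call a block of $\rho$ \emph{good} if its first and last cells each contain at least $\mu_e\gamma/2$ occurrences of $e$, for every $e$. By~(\ref{regular}), at most $2|E|\eta^5t$ blocks are not good. On those blocks we follow $\tilde\rho$.

Suppose that block $i+1$ is good, and consider the integer vector
\[
z_e=n_e(\rho[i\beta+\gamma])-n_e(\tilde\rho[i\beta]).
\]
If $\mu_e=0$ then $z_e=0$, and otherwise $z_e\ge\mu_e\gamma/2-2g_e>0$. Form a multigraph with $z_e$ copies of each edge $e$. Its edges are those used by the surrounding run, so it is weakly connected. It contains the vertex $\tilde v$ at which $\tilde\rho[i\beta]$ ends and the vertex $v$ at which $\rho[i\beta+\gamma]$ ends. Since the two prefixes start at the same vertex, outdegree minus indegree is the function $\mathbf 1_{\tilde v}-\mathbf 1_v$. By Euler's theorem, there is a walk from $\tilde v$ to $v$ that uses each edge $e$ exactly $z_e$ times.

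The movements of the two heads are linear functions of the edge counts. This walk is therefore a run of length $\gamma$ from $P_i$ to the exact configuration of $\rho$ at the end of the first cell of the block. In the same way, the vector
\[
n_e(\tilde\rho[(i+1)\beta])-n_e(\rho[(i+1)\beta-\gamma])
\]
gives a run from the configuration of $\rho$ at the start of the last cell to $P_{i+1}$. Between these two runs we follow $\rho$. Altogether we have changed at most a $2\eta+2|E|\eta^5$ fraction of the cells.
\end{proof}

We can now define our $(\min,+)$ formulas. On pieces of length $W_0$, put $V_0=\opt$. For $j\ge1$ and a piece $b$ of length $\beta_j$, let $\hat V_j(b)$ be the minimum, over all subdivisions of $b$ into $1/\eta$ consecutive pieces of length $W_{j-1}$, of the sum of their values $V_{j-1}$. For a piece of length $W_j$, put
\[
V_j(P,Q)=\min_{C\in\cuts(P,Q)}\ \sum_{\text{blocks }b\text{ of }C}\hat V_j(b).
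\]
By induction and subadditivity, $\opt(P,Q)\le V_j(P,Q)\le W_j$.

\begin{lemma}\label{upper}
Suppose that a run of length $W_k$ from $P$ to $Q$ is $(\eta^7,W_0)$-uniform. Then $V_k(P,Q)$ exceeds the total cost of its windows of level $0$ by at most $O(\eps W_k)$.
\end{lemma}
\begin{proof}
Define the \emph{excess} of a window of level $j$ as the value of $V_j$ on its two ends minus the total cost of its windows of level $0$, or as $0$ if this is negative. Let $Z_j$ be the total excess at level $j$. Then $Z_0=0$.

Fix $j\ge1$ and $e$. By uniformity and the triangle inequality, the left-hand sides of~(\ref{regular}) for all windows of level $j$ add up to at most $\eta^7\mu_eW_k$. So at most an $|E|\eta$ fraction of these windows are not regular. Each of them has excess at most $W_j$. For a regular window, use the cut and the cells of the run given by Lemma~\ref{fewcuts}, and bound $V_{j-1}$ by $W_{j-1}$ on each changed cell. This shows that its excess is at most the total excess of its cells plus $O(\eta W_j)$. Hence $Z_j\le Z_{j-1}+O(\eta W_k)$, and $Z_k=O(k\eta W_k)=O(\eps W_k)$.
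\end{proof}

\begin{theorem}\label{reduction}
Let $V^*$ be the minimum of $V_k[\Pi]$ over all $h\ge1$ with $2^{h+S}\le n$ and all plans $\Pi$ of scale $2^{h+S}$. Then
\[
\dist(w,L)\le V^*\le\dist(w,L)+O(\eps n).
\]
\end{theorem}
\begin{proof}
The first inequality follows from Lemma~\ref{plans}, since $V_k\ge\opt$.

For the second, put $\delta=\eta^7$ and $M=k^{16}$. We have $S/(\eps\delta^2)=O(k^{15}s/\eps^{15})$, which is at most $M$ for large $n$. Define $a_i$ by
\[
\log a_i=M^{1+i(q+2)}\qquad(0\le i\le J).
\]
The choice of $c_0$ gives $\log a_J\le(\log n)^{16/17}$. Apply Proposition~\ref{linear} to a derivation tree of a cheapest word of $L\cap\Gamma^n$. We obtain an index $i$, a tree $T'$ whose word has cost at most $\dist(w,L)+O(\eps n)$, and a trunk with $O(n/a_{i+1})$ segments.

Put $h_0=M\log a_i$, so that $h_q=M^qh_0=(\log a_{i+1})/M$. Truncate the run of each segment to a multiple of $2^{h_q}$ steps. This discards $O(n2^{h_q}/a_{i+1})=O(\eps n)$ steps in all. Concatenate the edge sequences of the truncated runs, and let $h$ be given by Lemma~\ref{regularity}. Each window of length $W_k=2^{h+S}$ lies within a single run. The uniform windows define a plan $\Pi$ which covers all but $O(\eps n)$ positions.

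It remains to bound the total cost of the windows of level $0$ inside them. Their complete excursions cost no more than the corresponding hanging subtrees of $T'$. Each of them also meets at most two incomplete excursions. Incomplete excursions of length at most $a_i$ contribute at most $2a_in/W_0=O(\eps n)$, because $W_0\ge a_i^M$. The longer ones contribute $O(\eps n)$ by Proposition~\ref{linear}. The total cost is therefore at most $\dist(w,L)+O(\eps n)$, and Lemma~\ref{upper} gives the same bound for $V_k[\Pi]$.
\end{proof}

\section{From Formulas to Samples}\label{tosample}

Fix $h$. For each level $j=1,\ldots,k$, divide the positions of $w$ into consecutive \emph{pages} of length $\beta_j$, the last one possibly shorter. Declare each page \emph{open} with probability $1/2$, independently for all pages and levels. We query a position if the $k$ pages containing it are all open. The expected number of queries is $n2^{-k}$.

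\begin{proposition}\label{sample}
From these queries one can compute numbers $F_k(P,Q)$ such that, with probability $1-n^{-\omega(1)}$,
\[
|F_k(P,Q)-V_k(P,Q)|\le3\eps W_k
\]
for all pieces $(P,Q)$ of length $W_k$ simultaneously.
\end{proposition}
\begin{proof}
A single page could meet the sides of many blocks if these sides are very short. To limit this dependence we will hide short sides. For $X\subseteq\{\text{left},\text{right}\}$, let $V_j^X$ and $\hat V_j^X$ be the values of a piece when the letters of its sides in $X$ are replaced by a new symbol, of cost 1 against every terminal. These values obey the same recursion as before. Hiding one more side changes a value by at most the length of that side, by induction on the level.

We define estimates $F_j^X$ and $\hat F_j^X$ recursively. Put $F_0^X=V_0^X$, and define $\hat F_j^X$ from $F_{j-1}^X$ in the same way as $\hat V_j$ from $V_{j-1}$. For a block $b$ of length $\beta_j$, let $X_b$ consist of $X$ and the sides of $b$ of length at most $\eta\beta_j$. The sides outside $X_b$ meet some number $p_b\le4$ of pages of level $j$. Let $\chi_b=2^{p_b}$ if these pages are all open, and $\chi_b=0$ otherwise. Thus $\mathbb{E}\chi_b=1$. Put
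\[
F_j^X(P,Q)=\min\Bigl(W_j,\ \min_{C\in\cuts(P,Q)}\ \sum_{\text{blocks }b\text{ of }C}\chi_b\,\hat F_j^{X_b}(b)\Bigr).
\]
By induction, $F_j^X$ depends only on letters in the sides outside $X$ whose pages of levels $1,\ldots,j$ are all open. So $F_k:=F_k^\emptyset$ can be computed from the queries.

We show by induction on $j$ that, with high probability,
\begin{equation}\label{error}
|F_j^X-V_j^X|\le3j\eta W_j\qquad\text{for all $X$ and all pieces of length }W_j.
\end{equation}
Condition on the pages of the levels below $j$, and assume~(\ref{error}) for $j-1$. The numbers $\hat F_j^{X_b}(b)\in[0,\beta_j]$ are then fixed, and
\[
|\hat F_j^{X_b}(b)-\hat V_j^{X}(b)|\le3(j-1)\eta\beta_j+2\eta\beta_j .
\]
It suffices to show that each sum $\sum_b\chi_b\hat F_j^{X_b}(b)$ is within $\eta W_j$ of its expectation $\sum_b\hat F_j^{X_b}(b)$.

Fix a piece, a set $X$ and a cut. The sum depends on at most $t+4$ pages of level $j$. The sides that are not hidden are disjoint and longer than $\eta\beta_j$, so each page meets at most $1/\eta+2$ of them. Opening or closing one page therefore changes the sum by at most $32\beta_j/\eta$. By the bounded differences inequality~\cite{McD}, the probability of a deviation greater than $\eta W_j=\eta t\beta_j$ is at most
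\[
2\exp\left(-\frac{2(\eta t\beta_j)^2}{(t+4)(32\beta_j/\eta)^2}\right)=2\exp(-\Omega(\eta^4t)).
\]
There are $O(n^4)$ pieces, four sets $X$ and $k$ levels. By Lemma~\ref{fewcuts} the total number of sums is $\exp(O(\eta^5t\log(1/\eta)))=\exp(o(\eta^4t))$. Since $\eta^4t\ge(\log n)/\eta$, the union bound gives failure probability $n^{-\omega(1)}$. Finally $3k\eta\le3\eps$.
\end{proof}

We can now prove our main result. In its statement, the constant in the query bound may depend on $\eps$.

\begin{theorem}\label{main}
For every context-free language $L$ there is a constant $K$ such that the following holds for every cost function $\kappa$ and every $0<\eps\le1/2$. There is a nonadaptive randomized algorithm which, given $n$ and query access to $w\in\Sigma^n$, makes
\[
O\bigl(n/2^{(\log n)^c}\bigr)\ \text{queries},\qquad c=\eps^3/K,
\]
and outputs with probability at least $2/3$ a number within $\eps n$ of $\dist(w,L)$.
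\end{theorem}
\begin{proof}
For small $n$, read the whole word. Otherwise draw the sample of Proposition~\ref{sample} for each of the at most $\log n$ values of $h$. If it contains more than $10n2^{-k}\log n$ positions in total, stop without making any query. By Markov's inequality this has probability at most $1/10$.

Output the minimum of $F_k[\Pi]$ over all $h$ and all plans of scale $2^{h+S}$. With probability $1-o(1)$ this minimum is within $3\eps n$ of $V^*$, since the pieces of a plan have total length at most $n$. By Theorem~\ref{reduction} it is then within $O(\eps n)$ of $\dist(w,L)$. The number of queries is $O(n/2^{(\log n)^{c_0/2}})$, and $c_0=\Omega(\eps^3)$. It remains to divide $\eps$ by a constant depending on the grammar.
\end{proof}

\begin{corollary}\label{testing}
Let $L$ be context-free and let $0\le\eps_1<\eps_2\le1$. Words at Hamming distance at most $\eps_1n$ from $L$ can be distinguished from words at distance more than $\eps_2n$ with $O(n/2^{(\log n)^c})$ nonadaptive queries, for some $c>0$. In particular, every context-free language has an $\eps$-tester with $o(n)$ queries for every $\eps>0$.
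\end{corollary}
\begin{proof}
Apply Theorem~\ref{main} to the Hamming cost with $\eps=(\eps_2-\eps_1)/3$, and compare the output with $(\eps_1+\eps_2)n/2$.
\end{proof}

\begin{remark}
Two-sided error cannot be avoided. The binary words with at least as many ones as zeros form a context-free language. Any set of at most $n/2$ answers is consistent with a word of this language. So a tester that never rejects a member needs more than $n/2$ queries to reject $0^n$.
\end{remark}

\section{Application to RNA Folding}\label{rna}

Fix a finite alphabet $\Sigma$ and a set of \emph{compatible} ordered pairs of letters. A \emph{folding} of $w$ is a noncrossing matching of its positions in which $(w_i,w_j)$ is compatible for each matched pair $i<j$. The RNA folding problem asks for the maximum number $f(w)$ of pairs in a folding.

\begin{corollary}\label{folding}
For every $\eps>0$ there is $c>0$ such that $f(w)$ can be estimated within $\eps n$ from $O(n/2^{(\log n)^c})$ nonadaptive queries.
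\end{corollary}
\begin{proof}
Add a blank terminal $\diamond$, and let $L$ be generated by the rules $A\to AA$ and $A\to\diamond$, together with $A\to aAb$ and $A\to ab$ for each compatible pair $(a,b)$. Put $\kappa(a,a)=0$, $\kappa(a,\diamond)=1/2$, and $\kappa(a,b)=1$ for distinct $a,b\in\Sigma$. A matched pair that disagrees with $w$ costs at least 1, so it can be replaced by two blanks without increasing the cost. Hence some cheapest word of $L\cap\Gamma^n$ is a folding of $w$ with blanks at the unmatched positions. It follows that $\dist(w,L)=n/2-f(w)$, and Theorem~\ref{main} applies.
\end{proof}

The length of a longest common subsequence of two words $x$ and $y$ over a fixed alphabet is a special case. Write the reverse of $y$ in a barred copy of the alphabet, append it to $x$, and declare only the pairs $(a,\bar a)$ compatible. This special case belongs to the line of work~\cite{AKO,MR,OAI}, and we claim no improvement for it.

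\end{document}
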